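# A counterexample to the Gorenstein symmetry conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field there is a finite-dimensional algebra whose self-injective dimension is at most three on one side and infinite on the other. It is obtained from a derived tensor functor that embeds the derived category of a finite-dimensional algebra properly into itself.

## 1. Introduction

The Gorenstein symmetry conjecture ([AR, p. 150], [ARS, Conjecture (13)]) asserts that an Artin algebra with finite self-injective dimension on one side has finite self-injective dimension on the other. We disprove it.

**Theorem A.** *Over every field there is a finite-dimensional algebra $\Gamma$ with $\operatorname{id}\Gamma_\Gamma\le 3$ and $\operatorname{id}{}_\Gamma\Gamma=\infty$.*

**Previous results.** If both dimensions are finite, they are equal [Za]. The conjecture holds when one dimension is at most one [AR], when the finitistic dimensions are finite [AR], and for virtually Gorenstein algebras [Be].

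The finitistic dimension conjecture was recently disproved over $\mathbb C$ [O1], and the Nakayama and Wakamatsu tilting conjectures over a field of characteristic two [O2]. These results leave Gorenstein symmetry open. The closest result is Shaul's noetherian ring with self-injective dimensions $1$ and $\infty$ [Sh]. That ring is not artinian.

A proof of the conjecture was announced in [Li]. It relies on Corollary 2.5 there, which states that if a set of modules $\mathcal X$ contains the ring, then every simple module in ${}^\perp(\mathcal X^\perp)$ is a summand of a member of $\mathcal X$. This fails for $S=k[x]/(x^3)$ and $\mathcal X=\{S,S/(x^2)\}$, because of the exact sequence $0\to S/(x^2)\to S\oplus k\to S/(x^2)\to0$.

**The approach.** Nicolás and Saorín [NS, Proposition 4.10 and Corollary 4.14] separate full faithfulness from generation. A compact self-orthogonal bimodule with the correct endomorphism ring gives a fully faithful derived tensor functor, whether or not it is tilting. We realize the non-tilting case with *the same algebra on both sides*.

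Throughout, $k_0$ is a prime field, $k$ is its algebraic closure, and $D=\operatorname{Hom}_k(-,k)$.

**Theorem B.** *There are a finite-dimensional $k$-algebra $A$, a finite-dimensional $A$-bimodule $T$, and a right $A$-module $K\ne0$ such that:*

1. *$\operatorname{pd}{}_AT\le3$ and $\operatorname{Ext}^{i}_A(T,T)=0$ for $i>0$;*
2. *the right action gives $A^{op}\cong\operatorname{End}({}_AT)$;*
3. *$K\otimes_A^{\mathbf L}T=0$.*

Thus $T\otimes^{\mathbf L}_A-$ is fully faithful but is not an equivalence. Non-tilting self-orthogonal modules of finite projective dimension and full rank were constructed by Chang and Tang [CT], starting from Krah's phantom [Kr]. The additional requirement here is condition 2, and our construction is independent of theirs.

*Proof of Theorem A from Theorem B.* Let $\Gamma=A\ltimes DT$ be the trivial extension; compare [FGR, Sh]. The inclusion $T\subset DA\oplus T=D\Gamma$ induces a map of left $\Gamma$-modules $\Gamma\otimes_AT\to D\Gamma$. Its components are the identity of $T$ and the map $DT\otimes_AT\to DA$ dual to the isomorphism in condition 2. Also $\operatorname{Tor}_i^A(DT,T)=D\operatorname{Ext}^i_A(T,T)=0$ for $i>0$. Hence
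$$D\Gamma\cong\Gamma\otimes^{\mathbf L}_AT,$$
and $\operatorname{id}\Gamma_\Gamma=\operatorname{pd}{}_\Gamma D\Gamma\le3$.

View $K$ as a right $\Gamma$-module. Then $K\otimes^{\mathbf L}_\Gamma D\Gamma=0$. If ${}_\Gamma\Gamma$ had a finite injective resolution, we would get $K=K\otimes_\Gamma^{\mathbf L}\Gamma=0$, a contradiction.

Self-injective dimensions are invariant under extension of the ground field. Descend $\Gamma$ to a finite extension of $k_0$, regard the result as a $k_0$-algebra, and extend scalars to any field containing $k_0$. ∎

**Plan.** We show that finitely many fixed presentations realize the endomorphism algebras of all rigid modules in a certain class (§3). From each of them we build a finite-dimensional algebra $A_i$, and we show that $A_i^{op}$ is itself one of those endomorphism algebras (§§4–5). So the derived category of each $A_i$ embeds properly in that of some $A_j$, and there must be a cycle (§6).

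The idea of a universal presentation comes from Higman [Hi]. Lemma 2.1 adapts Wall's cell trading [Wa], and was suggested by Efimov's version for dg categories [Ef]. The homogenization in §4 is in the spirit of [NRS, Ef].

## 2. Presentations with identities

Paths are composed like maps, and $y:v\to v'$ means $y=e_{v'}ye_v$. A **presentation** $\mathcal P$ consists of finitely many cells, each with a source and a target:

- The 0-cells and 1-cells are the vertices and arrows of a quiver, with path algebra $F$ over $k_0$.
- The 2-cells, or *relations*, are symbols $\rho$ with values in $F$. Repeated values and the value zero are allowed.
- The 3-cells, or *identities*, are formal sums $\sum f_i\rho_ig_i$, with $f_i,g_i\in F$, whose value in $F$ is zero.

Let $I$ be the ideal generated by the values of the relations, and put $R=R(\mathcal P)=F/I$. If $V$ is the vertex set, the **Euler tensor** is
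$$\chi(\mathcal P)=\sum_{\text{cells }c:v\to v'}(-1)^{\dim c}\,v\otimes v'\in\mathbb ZV\otimes\mathbb ZV .$$

Let $C_j(\mathcal P)$ be the sum of the bimodules $Re_{v'}\otimes e_vR$ over the $j$-cells $v\to v'$. We call such sums *free*. They form a complex: an arrow $x$ has boundary $x\otimes1-1\otimes x$, the boundary of a relation is its noncommutative derivative, and the boundary of an identity is its defining sum.

The standard exact sequence
$$0\to I/I^2\to C_1\to C_0\to R\to0$$
(see [Le]) gives $H_0=R$ and $H_1=0$. It also shows that **every 2-cycle $v\to v'$ is the boundary of an identity that can be adjoined**. Indeed, a lift of the cycle to a formal sum has value in $I^2$. This value can be cancelled by terms $f\rho g$ with $g\in I$, and these terms vanish in $C_2$.

A *module* $X$ over $\mathcal P$ is a finite-dimensional left $k\otimes R$-module. Its cohomology $H^*(\mathcal P,X)$ is that of $\operatorname{Hom}_{R\text{-}R}(C_\bullet,\operatorname{End}_kX)$, whose terms are
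$$C^j(\mathcal P,X)=\bigoplus_{j\text{-cells }v\to v'}\operatorname{Hom}_k(X_v,X_{v'}).$$
Thus $H^0=\operatorname{End}X$ and $H^1=\operatorname{Ext}^1(X,X)$. We call $X$ **rigid** if $H^1=H^2=H^3=0$.

Suppose that we adjoin cells and extend $X$. Restriction of cochains is surjective. Its kernel, the *relative complex*, consists of the cochains on the new cells. If it is acyclic, then cohomology and endomorphism algebra are unchanged. This applies to the following two moves.

**(M1)** Adjoin arrows and relations, and let the new arrows act on $X$ so that the new relations hold. Require the derivative of the new relations with respect to the new arrows to be bijective at $X$.

**(M2)** Let $y=(y_i)$ be a finite tuple in $R$. Let $L$ be an operator on such tuples, with components of the form $\sum f\,y_j\,g$, whose $i$-th output has the same source and target as its $i$-th input. Suppose that $L(y)=0$ in $R$, and that $L$ acts injectively, hence bijectively, on the corresponding tuples of linear maps between the spaces $X_v$. Then $y$ acts as zero on $X$. Adjoin relations $\rho_i$ with values lifting the $y_i$. Adjoin also the components of $L(\rho)$ as identities, after subtracting combinations of old relations to make their values zero.

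The relative complex of (M2) is $L$, in degrees 2 and 3. So (M2) imposes $y=0$ without changing the cohomology or the Euler tensor.

An element of $\mathbb ZV$ is *strictly positive* if all its coefficients are positive. An idempotent is *full* if it generates the unit ideal.

**Lemma 2.1 (change of vertices).** *Let $\mathcal P$ have vertex set $V$, and let $V'$ be a finite nonempty set. Let $\mu:\mathbb ZV'\to\mathbb ZV$ send every $p\in V'$ to a strictly positive element, and suppose $(\mu\otimes\mu)\chi'=\chi(\mathcal P)$. Then there is a presentation $\mathcal P'$ with vertex set $V'$, Euler tensor $\chi'$ and full vertex idempotents, together with a Morita equivalence between $R(\mathcal P)$ and $R(\mathcal P')$ that preserves the cohomology of modules.*

*Proof.* Replace each vertex $v$ by isomorphic copies $(p,v,i)$, where $p\in V'$ and $1\le i\le\mu(p)_v$. This gives a finitely presented algebra $R'$ Morita equivalent to $R$. Let $e_p$ be the sum of the idempotents with first index $p$. It is full. The complex $C_\bullet(\mathcal P)$ corresponds to a complex $C$ of finitely generated projective $R'$-bimodules. Its class in $K_0$ is the combination $\chi'$ of the free bimodules attached to the $e_p$.

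Choose a finite presentation of $R'$ on $V'$ without identities. Let $C'$ be its complex, and lift the identity of $R'$ to a map $C'\to C$. The cone is exact in degrees $\le1$. So its second homology, $\operatorname{coker}(H_2C'\to H_2C)$, is finitely generated. Kill it by adjoining zero relations and mapping them to suitable cycles of $C$.

The cone is now exact except in its top degree 3. Its homology $Z$ is therefore finitely generated projective, of class $\chi''-\chi'$, where $\chi''$ is the current Euler tensor. Every finitely generated projective bimodule is a summand of a free one. Hence $Z\oplus F_1\cong F_2$ for free bimodules whose formal difference $F_2-F_1$ is $\chi''-\chi'$.

Adjoin zero relations corresponding to $F_1$ and map them to zero. This replaces $Z$ by $F_2$. Each basis element of $F_2\subset C_3\oplus C_2'$ projects to a 2-cycle of $C'$. Adjoin an identity with that boundary, and use the other projection, with the appropriate sign, to extend the chain map. The cone becomes acyclic, so the map is a homotopy equivalence. The Euler tensor is now $\chi'$. ∎

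Call a presentation **normal** if every relation is a sum of at most $c$ signed paths of length $\le2$, and every identity is a sum of at most $c$ terms $\pm\rho$, $\pm x\rho$, $\pm\rho x$, with $x$ an arrow. Here $c$ is a sufficiently large constant depending only on $k_0$.

**Lemma 2.2 (normal form).** *Every presentation can be replaced by a normal one with the same vertices, algebra, Euler tensor and cohomology of modules. The old arrows can be retained.*

*Proof.* Rescale relations and identities so that their coefficients are integers. Consider terms built from arrows, zeros and vertex units by addition, negation and multiplication. Put $[x]=x$ for an arrow. For every other term $t$ used below, including subterms, adjoin an arrow $[t]$ and its *defining relation*, one of
$$[0],\qquad [1_v]-e_v,\qquad [s+t]-[s]-[t],\qquad[-s]+[s],\qquad[st]-[s][t].$$
Encode an equation $s=t$ by a relation with value $[s]-[t]$. Replace each original relation by an equation $t_\rho=0$. Its value changes by a combination of defining relations, so this is a change of basis in $C_2$.

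Encode an equational derivation by adjoining two cells for each line. One is the relation encoding that line. The other is an identity expressing it through its premises and defining relations. For instance, multiplying $s=t$ by $a$ uses
$$[as]-[at]=([as]-[a][s])-([at]-[a][t])+[a]([s]-[t]).$$
Associativity uses the defining relations of $(ab)c$ and $a(bc)$, that of $ab$ multiplied by $[c]$, and that of $bc$ multiplied by $[a]$. The other ring axioms, the axiom for the characteristic, and the rules of equality likewise give normal identities of bounded length.

All these cells are added in cancelling pairs. They can be collapsed: evaluate each $[t]$, send defining relations to zero, and replace each line by its justification. This is a homotopy equivalence onto the complex of the original presentation without its identities.

Now let $z=\sum f_i\rho_ig_i$ be an original identity. Derive
$$\sum f_it_{\rho_i}g_i=\sum f_i0g_i$$
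twice. First derive it by multiplying and adding the equations $t_{\rho_i}=0$; the last line collapses to $z$. Then derive it from the ring axioms alone, which is possible because $z$ has value zero; this last line collapses to zero. Replace $z$ by the difference of the two last lines. The collapse extends to a homotopy equivalence of the full complexes. ∎

## 3. Finitely many universal presentations

Fix the set $V_0=\{q,a,b,q',a',b'\}$ and the tensor
$$\chi_0=q\otimes b-a\otimes q+q'\otimes b'+a'\otimes q'.$$
An **input** is a pair $(\mathcal Q,X)$, where $\mathcal Q$ has vertex set $V_0$, Euler tensor $\chi_0$ and full vertex idempotents, and $X\neq0$ is rigid. The number of cells of $\mathcal Q$ is not bounded.

**Theorem 3.1.** *There is a finite list of normal presentations $\mathcal U$ with the following properties.*

1. *The vertex set of each $\mathcal U$ contains $V_0$ and a further vertex $\omega$. Every vertex $v$ has a loop and an arrow $j_v:v\to\omega$, and*
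$$\chi(\mathcal U)=\chi_0+q\otimes\omega-\omega\otimes q.$$
2. *Call a module over $\mathcal U$ **good** if it is rigid, it is nonzero at every vertex, and all $j_v$ act injectively. For every input $(\mathcal Q,X)$, some $\mathcal U$ in the list has a good module $\widehat X$ with $\operatorname{End}\widehat X\cong\operatorname{End}X$.*

The proof stores all parallel arrows of $\mathcal Q$ in one column. The incidences between the cells of $\mathcal Q$ are stored in the module $\widehat X$, as rigid solutions of fixed equations.

### Step 1. Preparing the input

Since $e_q$ is full, we can adjoin arrows with defining relations so that, for every $v$, the arrows $v\to q$ are jointly injective on $X_v$. Then make $\mathcal Q$ normal.

Let $n_j$ be the number of $j$-cells $v\to v'$. The integer $e=n_2-n_1-n_3$ depends only on $v,v'$ and $\chi_0$. If $e>0$, adjoin $e$ *spare arrows*, acting as zero on $X$. If $e<0$, adjoin $-e$ *spare relations* with value zero. Spare cells occur in no other cell.

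Pad with cancelling pairs of two kinds: an arrow with a relation killing it, and a zero relation with the identity consisting of that relation. We obtain $\mathcal Q^+$ with
$$(n_1,n_2,n_3)=(n,2n,n)\qquad\text{for all }v,v',$$
where $n\ge2$ is invertible in $k$. From now on $\mathcal Q$ denotes $\mathcal Q^+$ without its spare cells. The module $X$ is still rigid over $\mathcal Q$.

Put $\ell=\operatorname{char}k$ in positive characteristic and $\ell=2$ otherwise. Let $\Omega\subset k^\times$ be the orbit of a primitive $(\ell^n-1)$-th root of unity under $\lambda\mapsto\lambda^\ell$. It has $n$ elements. For vectors $r_\lambda$ indexed by $\Omega$,
$$r_{\lambda^\ell}=\ell\lambda^{\ell-1}r_\lambda\ \text{ for all }\lambda\quad\Longrightarrow\quad r=0,\tag{1}$$
because the factors multiply around the orbit to $\ell^n\ne1$.

For each $v,v'$, index the arrows by $\Omega$, and do the same for the identities. Divide the relations into two *files*, each indexed by $\Omega$, with the spare relations in the first. Order all arrows and all relations linearly.

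The *shape* of a relation records its file and its expression, with the arrows renamed $1,2,\dots$ in increasing order. The *shape* of an identity records its expression together with the files and expressions of the relations in it, again after order-preserving renaming. Shapes remember sources and targets. By normality there are only finitely many possible shapes. The *type* of the input is the set of shapes that occur, so there are finitely many types.

Fix a type. We construct one presentation for all inputs of this type. Until Step 6, every representation $W$ of the *quiver* of any such $\mathcal Q^+$ will determine a *test module* $\widehat W$, by an exact functor. Each move is valid on all test modules, and the cells it adjoins depend only on the type.

Equations below are meant in the algebra under construction, after finitely many such moves. We use only finitely many instances of each statement, and the list of instances depends only on the type.

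### Step 2. Columns

Start with the vertices $V_0$ and put $\widehat W_v=W_v$. Given a vertex $v$, we may adjoin a vertex $Yv$, arrows
$$d,s:Yv\to Yv,\qquad u:v\to Yv,\qquad w:Yv\to v,$$
and relations
$$sd-d^\ell s,\qquad su-u,\qquad ws-w+(wu-1)w.\tag{2}$$
We use the same four letters for every $v$. The Euler tensor is unchanged.

Let $\widehat W_{Yv}$ be the space of functions $\varphi:\Omega\to\widehat W_v$. Put $(d\varphi)(\lambda)=\lambda\varphi(\lambda)$ and $(s\varphi)(\lambda)=\varphi(\lambda^\ell)$. Let $u$ be the inclusion of the constant functions and $w$ the average. Then $s-1+uw$ is invertible. We regard maps between such spaces as block matrices indexed by $\Omega$.

The relative complex is acyclic. First, an endomorphism of $\widehat W_{Yv}$ that commutes with $d$ and kills $u$ is zero, so $H^0=0$.

Next let $(\dot d,\dot s,\dot u,\dot w)$ be a 1-cocycle. Using the off-diagonal and then the diagonal blocks of a 0-cochain, we may assume that $\dot d$ is block diagonal and $\dot u=0$. The $(\lambda,\lambda^\ell)$ blocks of the first linearized relation give $\dot d=0$, by (1). Its other blocks show that $\dot s$ is supported on the positions $(\lambda,\lambda^\ell)$. The second relation then gives $\dot s=0$. The third gives $\dot w(s-1+uw)=0$, so $\dot w=0$. Thus $H^1=0$, and $H^2=0$ by counting dimensions.

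Multiplying the third relation by $u$ gives $(wu-1)wu=0$. By (M2), $wu=1$, and then $ws=w$.

In this way adjoin $Yv$ and $Y^2v$ for all $v\in V_0$, and $\omega=Y^3q$. These are all the vertices. For $v,v'\in V_0$, adjoin an arrow $x_{vv'}:v\to Yv'$, acting as the column of all arrows $v\to v'$ of $W$.

The cochains on these columns are exactly the 1-cochains of the quiver of $\mathcal Q^+$. The long exact sequence therefore gives:

**(∗)** The functor $W\mapsto\widehat W$ induces isomorphisms on endomorphisms and on self-extensions, and $H^2(\widehat W)=H^3(\widehat W)=0$.

Steps 3–5 use only (M1) and (M2), so they preserve (∗). Steps 3 and 4 also preserve the Euler tensor.

### Step 3. Diagonal elements

Call $Z:Yv\to Yv'$ *diagonal* if $Zd=dZ$. For arbitrary $Z:Yv\to Yv'$ and $r:v\to Yv'$, put
$$S(Z,r)=(Zd-dZ-rw,\ Zu).$$
This operator is injective on test modules. Indeed, for an element of its kernel, the diagonal blocks give $r=0$. Then $Z$ is block diagonal, and $Zu=0$ gives $Z=0$. So for any $x:v\to Yv'$, move (M1) adjoins a solution of $S(Z,r)=(0,x)$.

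**Claim 1.** *Let $y:v\to v'$, where $Yv$ and $Yv'$ exist. There is a diagonal $Y(y)$ with $Y(y)u=uy$ and $wY(y)=yw$.*

Solve $S(Z,r)=(0,uy)$ and put $Z'=Zs-sZ$. By (2),
$$Z'd-d^\ell Z'-\sum_{i=0}^{\ell-1}d^i\,rw\,d^{\ell-1-i}s+s\,rw=0,\qquad Z'u=0.$$
The operator on $(Z',r)$ given by these left sides is injective on test modules. Its $(\lambda,\lambda^\ell)$ blocks give $r=0$ by (1). The other blocks, together with $Z'u=0$, then give $Z'=0$.

By (M2), $Y(y):=Z$ commutes with $d$ and $s$. Now $(wZ-yw)(s-1+uw)=0$, and another use of (M2) proves the claim. On test modules, $Y(y)$ applies $y$ pointwise.

**Claim 2.** *For $v,v'\in V_0$ and $x:v\to Yv'$, there is a diagonal $\Delta(x)$ with $\Delta(x)u=x$.*

Write $\bar d,\bar u,\bar w$ for the arrows adjoined with $Y^2v'$. Apply (M1) to the identity of $Yv'$, regarded as a column with source $Yv'$. We get $m:Y^2v'\to Yv'$ and $r:Yv'\to Yv'$ with
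$$m\bar d-dm=r\bar w,\qquad m\bar u=1.$$
Claim 1, applied to $d$ and to $u$, gives
$$S\bigl(mY(d)-dm,\ rd-dr\bigr)=0,\qquad S\bigl(mY(u)-1,\ ru\bigr)=0.$$
By (M2), $rd=dr$ and $ru=0$. Thus $S(r,0)=0$, and (M2) gives $r=0$. Now take $\Delta(x)=mY(x)$.

Two consequences follow by (M2), for $v,v'\in V_0$. A diagonal element $Z$ is determined by $Zu$. Also,
$$Zd-dZ=rw\quad\Longrightarrow\quad r=0,\tag{3}$$
since $S(Z-\Delta(Zu),r)=0$.

### Step 4. Reindexing

A *function* $h$ will mean a choice of a map $\Omega\to\Omega$ for each input of our type. For each function needed and each $v\in V_0$, adjoin loops $F_h,d_h$ at $Yv$ with relations
$$F_hd-d_hF_h,\qquad d_hd-dd_h-(F_hu-u)w.$$
They act by $(F_h\varphi)(\lambda)=\varphi(h(\lambda))$ and $(d_h\varphi)(\lambda)=h(\lambda)\varphi(\lambda)$. Only this action depends on the input.

The derivative of the relations is
$$S_h(Z,\psi)=(Zd-d_hZ-\psi F_h,\ \ \psi d-d\psi-Zuw).$$
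It is injective on test modules, even for $Z,\psi:Yv\to Yv'$. For an element of the kernel, the second component gives $Zu=0$ and shows that $\psi$ is block diagonal. The $(\lambda,h(\lambda))$ blocks of the first component give $\psi=0$. Then $Z$ is supported on these blocks, and $Zu=0$ gives $Z=0$. So this is a move (M1). By (3), $F_hu=u$ and $d_h$ is diagonal.

For a diagonal element $y$, define $h^*y=\Delta(F_hyu)$. Direct substitution gives
$$S_h\bigl(F_hy-(h^*y)F_h,\ \ d_h(h^*y)-(h^*y)d_h\bigr)=0.$$
Hence, by (M2),
$$F_hy=(h^*y)F_h.\tag{4}$$
Diagonal elements are determined by their products with $u$. It follows that $h^*$ preserves sums, products and units, and that $h^*d=d_h$.

Let $h''=h'\circ h$, and put $Z=F_hF_{h'}-F_{h''}$ and $\psi=h^*d_{h'}-d_{h''}$. Then
$$Zd-d_{h''}Z-\psi F_hF_{h'}=0,\qquad \psi d-d\psi-Zuw=0.$$
On test modules the operator in these equations is $S_{h''}$. Thus $F_hF_{h'}=F_{h''}$, and
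$$h^*(h'^*y)=(h'\circ h)^*y.\tag{5}$$

### Step 5. The vertex ω

For $(v,v')=(q,Y^2q)$, $(Yq,Yq)$ and $(Y^2q,q)$, adjoin arrows $Z:Yv\to Yv'$ and $\xi:Yv\to v'$, acting as zero. Adjoin the relations $Zd-dZ-u\xi$ and $Zu$. Their derivative is injective, by the argument used for $S$, and its source and target have equal dimension. So this is a move (M1).

It changes the Euler tensor by $v\otimes Yv'-Yv\otimes v'$. The three changes add up to $q\otimes\omega-\omega\otimes q$.

By Step 1, the elements $Y^i(x_{vq}):Y^iv\to Y^{i+1}q$, for $i=0,1,2$, act injectively on $\widehat X$. Compose them with arrows $u$ to reach $\omega$, and adjoin the composites as the arrows $j_{Y^iv}$, with defining relations. Adjoin also a loop equal to the unit at each vertex, and take the one at $\omega$ as $j_\omega$. Call the resulting presentation $\mathcal U'$.

### Step 6. Imposing the relations and identities

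For a shape $\sigma$ of our type, let $\Omega_\sigma\ne\emptyset$ be the set of positions of cells of that shape. Choose a retraction $\Omega\to\Omega_\sigma$, so that each $\lambda\in\Omega$ determines a cell of shape $\sigma$. For each letter $\xi$ of $\sigma$, let $h_{\sigma\xi}(\lambda)$ be the position of the arrow or relation for which $\xi$ stands in that cell.

If $\xi:v\to v'$ is an arrow letter, put $y_{\sigma\xi}=h_{\sigma\xi}^*\Delta(x_{vv'})$. For a relation shape $\sigma$, let $p_\sigma$ be its expression evaluated at the $y_{\sigma\xi}$.

Choose constant functions $h_0,h_1$ with different values, and put $\theta=d_{h_1}-d_{h_0}$. It acts as a nonzero scalar. Let $h_\sigma$ agree with $h_1$ on $\Omega_\sigma$ and with $h_0$ elsewhere, and put $c_\sigma=d_{h_\sigma}-d_{h_0}$. For each file of relations $v\to v'$, put
$$f=\sum_\sigma c_\sigma p_\sigma u:v\to Yv',$$
summing over the shapes in that file. On $\widehat W$, this is $\theta$ times the column of values of those relations on $W$.

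If a function $h$ takes values in $\Omega_\sigma$, then (5) gives $h^*c_\sigma=\theta$, and $h^*c_{\sigma'}=0$ for the other shapes in the file. So (4) gives
$$F_hf=\theta\,(h^*p_\sigma)\,u.\tag{6}$$

Let $\tau$ be an identity shape, and let $\rho$ be a relation letter in it, of shape $\sigma$. Put $g_{\tau\rho}=h_{\tau\rho}^*p_\sigma$. Because renaming preserves order, $\tau$ determines which of its arrow letters $\xi'$ corresponds to a given letter $\xi$ of $\sigma$, and $h_{\sigma\xi}\circ h_{\tau\rho}=h_{\tau\xi'}$. By (5), $g_{\tau\rho}$ is therefore the expression of $\rho$ evaluated at the $y_{\tau\xi'}$.

Now adjoin the following relations, writing $\langle y\rangle$ for a new relation with value $y$:

- all $\langle f\rangle$ and all $\langle g_{\tau\rho}\rangle$;
- for each spare arrow $v\to v'$, the relation $\langle wF_hx_{vv'}\rangle$, where $h$ is constant at its position.

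Let $z_\tau$ be the expression of $\tau$ with $y_{\tau\xi}$ substituted for each arrow letter $\xi$, and $\langle g_{\tau\rho}\rangle$ for each relation letter $\rho$. Its value in $R(\mathcal U')$ is zero, since $\tau$ is an identity in a path algebra. Together with (6), this shows that the following expressions have value zero in $R(\mathcal U')$.

**(I1)** For each $g=g_{\tau\rho}$, with $f$ the column for the file of $\rho$:
$$\theta\bigl(\langle g\rangle d-d\langle g\rangle+\langle g\rangle uw\bigr)-F_{h_{\tau\rho}}\langle f\rangle w.$$

**(I2)** For each $v,v'$, the sum $\sum_\tau c_\tau z_\tau u$ over the identity shapes $v\to v'$.

**(I3)** For each spare relation, $wF_h\langle f\rangle$, where $f$ is the column for its file and $h$ is constant at its position.

Subtract combinations of relations of $\mathcal U'$ to make these into identities, and adjoin them. This defines $\mathcal U$, and $\widehat X$ is a module over it.

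We compute the Euler tensor. For each $v,v'$, the arrow $x_{vv'}$, the two relations $\langle f\rangle$ and the identity (I2) cancel. The relations $\langle g\rangle$ cancel against (I1). The cells associated with spare cells contribute $e\,v\otimes v'$, with $e$ as in Step 1. Adding the vertices $V_0$ and the contribution of Step 5 gives the required tensor.

### Step 7. Rigidity

By (∗), $\operatorname{End}\widehat X\cong\operatorname{End}X$.

Also by (∗), any self-extension of $\widehat X$ over $\mathcal U$ has the form $\widehat W$, for a self-extension $W$ of the quiver representation $X$. The relations of Step 6 say that $W$ satisfies the relations of $\mathcal Q$ and that the spare arrows vanish on it. Hence $W$ splits, and $H^1(\mathcal U,\widehat X)=0$.

Since $H^3(\mathcal U',\widehat X)=0$, to prove $H^3(\mathcal U,\widehat X)=0$ it suffices to show that the relative differential for Step 6 is onto. Take $\varphi\in C^2(\mathcal Q^+,X)$. Assign to $\langle f\rangle$ the corresponding column of $\theta\varphi$. Assign to $\langle g_{\tau\rho}\rangle$ the diagonal matrix whose $\lambda$-th block is the value of $\varphi$ at position $h_{\tau\rho}(\lambda)$ in the file of $\rho$.

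The coboundary of this cochain is zero on (I1). On (I2) it is $\theta$ times the coboundary of $\varphi$. On (I3) it is $\theta$ times the values of $\varphi$ on the spare relations. These last two components can be prescribed arbitrarily, because $H^3(\mathcal Q,X)=0$ and the spare relations occur in no identity. Moreover, the differential surjects onto the (I1) components, because $Z\mapsto Zd-dZ+Zuw$ is bijective on test modules. Hence it is onto.

Finally, $q\otimes\omega-\omega\otimes q$ contributes nothing to the Euler characteristic of $C^\bullet(\mathcal U,\widehat X)$. That characteristic therefore equals the one of $C^\bullet(\mathcal Q,X)$, which is $\dim\operatorname{End}X$. This forces $H^2(\mathcal U,\widehat X)=0$.

The space $X_v$ is nonzero for every $v\in V_0$, since $e_v$ is full. So $\widehat X$ is good. Applying Lemma 2.2 to $\mathcal U$ completes the proof of Theorem 3.1. ∎

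## 4. A finite-dimensional model

**Proposition 4.1.** *Let $\mathcal U$ be normal, with vertex set $V$. There is a presentation $\mathcal P$, with vertices $(v,l)$ for $v\in V$ and $0\le l\le3$ together with some extra vertices, such that:*

1. *Its relations are homogeneous quadratic, and no arrow ends at $(v,0)$. Its arrows include $t:(v,l)\to(v,l+1)$, and copies $x:(v,l)\to(v',l+1)$ of each arrow $x:v\to v'$ of $\mathcal U$.*
2. *The algebra $\Lambda=k\otimes R(\mathcal P)$ is finite-dimensional, and $C_\bullet(\mathcal P)$ is a bimodule resolution. In particular, $\operatorname{gldim}\Lambda\le3$.*
3. *A module $X$ over $\mathcal U$ gives a $\Lambda$-module $\widetilde X$ with $\widetilde X_{(v,l)}=X_v$, with $t$ acting as the identity, and with zero spaces at the extra vertices. We have $\operatorname{End}\widetilde X\cong\operatorname{End}X$ and $\operatorname{Ext}^*_\Lambda(\widetilde X,\widetilde X)\cong H^*(\mathcal U,X)$.*
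4. *If $\pi$ sends $(v,l)$ to $v$ and the extra vertices to zero, then $(\pi\otimes\pi)\chi(\mathcal P)=\chi(\mathcal U)$.*

*Proof.* **Homogenization.** Begin with the vertices $(v,l)$ and the stated arrows. Call $l$ the level. Starting at each of the levels 0 and 1, impose the commutators $xt-tx$. Impose also the relations $\rho^h$, obtained from those of $\mathcal U$ by padding each path with $t$'s to length two.

For each relation $\rho$, consider $t\rho^h-\rho^ht$. For each identity of $\mathcal U$, consider its homogenization to length three. The values of these expressions vanish on setting $t=1$, so they are combinations of products of an arrow and a commutator. Subtracting these combinations gives identities from level 0 to level 3.

Over a $j$-cell of $\mathcal U$ there now lie $4-j$ cells of dimension $j$ and $3-j$ cells of dimension $j+1$. They are arranged as the vertices and edges of a subdivided interval. Setting $t=1$ and collapsing these intervals gives a map from $C^\bullet(\mathcal U,X)$ to the cochain complex of $\widetilde X$. Filter by the dimension of the underlying cell of $\mathcal U$. On graded pieces the map is the inclusion of the constants into the cochains of an interval, so it is a quasi-isomorphism. The same count gives the formula in part 4.

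**Making the complex exact.** The presentation just built is dual to a graded linear category $B$ on its vertices. A basis of $B(i,j)$ is dual to the cells $i\to j$, and degree is difference of levels. The product $B_1\otimes B_1\to B_2$ is dual to the relations. The products into $B_3$ are dual to the $x\rho$ parts and to minus the $\rho x$ parts of the identities. Associativity says exactly that the identities have value zero. Conversely, any such category on four levels gives a presentation.

For each object $i$ of level 0, add a copy $i'$ at level 1. For each object $j$ of level 3, add a copy $j'$ at level 2. Let a bar send copies to their originals. Define $B'(y,z)=B(\bar y,\bar z)$ when the level of $y$ is less than that of $z$. The only other morphisms are scalar multiples of identities. Let $\mathcal P$ be the presentation dual to $B'$.

Since $B$ is a full subcategory of $B'$, every new cell starts or ends at an extra vertex, and every new term in an old cell passes through one. So the cochain complex of $\widetilde X$, extended by zero, is unchanged. So is the formula in part 4.

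Every degree-two morphism of $B'$ factors through the copy of its source or of its target. Using only relations of degree two, any product along $i\to y\to z\to j$ can be rewritten first along $i\to i'\to z\to j$ and then along $i\to i'\to j'\to j$. The space of the latter products is exactly $B(i,j)$. Hence $B'$ is generated in degree one, with quadratic relations.

Dually, let $E$ be the span of the arrows of $\mathcal P$. The relations form a basis of a subspace $W\subset E^{\otimes2}$, and the identities form a basis of $EW\cap WE\subset E^{\otimes 3}$. Thus $C_\bullet(\mathcal P)$ is the Koszul bimodule complex of $R=R(\mathcal P)$. The one-sided Koszul complex is exact in weights one and two. In weight three it is the exact sequence
$$0\to EW\cap WE\to E\otimes W\to R_2\otimes E\to R_3\to0.$$
There are no paths of greater length. So the bimodule complex is a resolution, by Nakayama's lemma. ∎

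## 5. An algebra that is also an input

Fix a presentation $\mathcal U$ from Theorem 3.1 that has a good module. Take $\mathcal P$, $\Lambda$ and $\pi$ from Proposition 4.1. Let $G$ be the free abelian group on the vertices of $\mathcal P$. Identify the vertex $i$ with the class of the right projective module $P_i=e_i\Lambda$.

### Construction of the algebra

Each $P_{(v,0)}$ is one-dimensional. Let $x_v$ be a loop of $\mathcal U$ at $v$, and define right $\Lambda$-modules
$$\begin{aligned}
K_{v,l}&=\operatorname{coker}\bigl(t^l:P_{(v,0)}\to P_{(v,l)}\bigr)\qquad(1\le l\le3),\\
J_v&=\operatorname{coker}\bigl(j_v:P_{(v,0)}\to P_{(\omega,1)}\bigr),\\
L_v&=\operatorname{coker}\bigl((t,x_v):P_{(v,0)}^2\to P_{(v,1)}\bigr).
\end{aligned}\tag{7}$$
All three maps are injective. For the first, $t^l\ne0$ because it acts nontrivially on $\widetilde X$ for a good $X$. For the others, the arrows are linearly independent in $\Lambda$.

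Let $\mathcal K$ consist of the $K_{v,l}$ and the projectives at the extra vertices. Their classes form a basis of $\ker\pi$. Put $\kappa=\sum_{K\in\mathcal K}[K]$.

Let $\mathcal M$ consist of all $P_i$, $K_{v,l}$ and $J_v$. Let $\mathcal M'$ consist of these and the $L_v$. For every good $X$,
$$K\otimes^{\mathbf L}_\Lambda\widetilde X=0\quad(K\in\mathcal K),\qquad \operatorname{Tor}^\Lambda_{>0}(M,\widetilde X)=0\quad(M\in\mathcal M).\tag{8}$$

Let $\mathcal S\subset\mathcal S'\subset G$ be the monoids generated by the classes in $\mathcal M$ and in $\mathcal M'$. Call $g$ *ample* for one of these monoids if it contains $g-[P_i]$ for every $i$. In that case it contains $g_0+ng$ for any $g_0\in G$ and all large $n$.

If $\pi(g)\in\pi(\mathcal S)$, then $g+n\kappa\in\mathcal S$ for large $n$, and likewise for $\mathcal S'$. Since $\pi[J_v]=\omega-v$, the element $b+\omega$ has an $\mathcal S$-ample lift. Since $\pi[L_v]=-v$, every element has an $\mathcal S'$-ample lift.

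Write $\Phi(\gamma,\alpha,\beta)=\gamma\otimes\beta+\alpha\otimes\gamma$, so that
$$\chi(\mathcal U)=\Phi(q,-a-\omega,b+\omega)+\Phi(q',a',b').$$
Lift the six arguments to $\gamma,\alpha,\beta,\gamma',\alpha',\beta'\in G$, with $\beta$ ample for $\mathcal S$, and $\alpha,\gamma'$ ample for $\mathcal S'$. By Proposition 4.1(4),
$$\Phi(\gamma,\alpha,\beta)+\Phi(\gamma',\alpha',\beta')-\chi(\mathcal P)=\sum_{K\in\mathcal K}\bigl([K]\otimes g_K+g'_K\otimes[K]\bigr)$$
for some $g_K,g_K'\in G$. Replacing $\gamma$ by $\gamma+n\kappa$ adds $n\beta$ to each $g_K$ and $n\alpha$ to each $g'_K$. So we may assume $g_K\in\mathcal S$ and $g'_K\in\mathcal S'$.

Expanding gives a finite list of pairs $(M'_e,M_e)\in\mathcal M'\times\mathcal M$, each with a member in $\mathcal K$, such that
$$\chi(\mathcal P)+\sum_e[M'_e]\otimes[M_e]=\Phi(\gamma,\alpha,\beta)+\Phi(\gamma',\alpha',\beta').\tag{9}$$
Define
$$N=\bigoplus_eDM'_e\otimes_kM_e,\qquad A_{\mathcal U}=\Lambda\ltimes N.$$
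This algebra does not depend on the choice of a good module.

**Proposition 5.1.** *Let $X$ be good, and put $A=A_{\mathcal U}$ and $T=A\otimes_\Lambda\widetilde X$. Then $\operatorname{pd}{}_AT\le3$, $\operatorname{Ext}_A^{>0}(T,T)=0$ and $\operatorname{End}_AT\cong\operatorname{End}X$. Moreover, $K\otimes^{\mathbf L}_AT=0$ for some right $A$-module $K\ne0$.*

*Proof.* By (8), $T=A\otimes^{\mathbf L}_\Lambda\widetilde X$. This gives the bound on projective dimension. By adjunction,
$$\mathbf R\!\operatorname{Hom}_A(T,T)\cong\mathbf R\!\operatorname{Hom}_\Lambda(\widetilde X,\widetilde X)\oplus\bigoplus_eD(M'_e\otimes_\Lambda^{\mathbf L}\widetilde X)\otimes_k(M_e\otimes_\Lambda^{\mathbf L}\widetilde X).$$
Every term of the last sum vanishes by (8). So induction gives isomorphisms on endomorphisms and self-extensions in all degrees, and Proposition 4.1(3) applies.

Finally, regard $K=K_{q,1}\ne0$ as an $A$-module through $A\to\Lambda$. Then $K\otimes_A^{\mathbf L}T=K\otimes_\Lambda^{\mathbf L}\widetilde X=0$. ∎

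**Proposition 5.2.** *There is an input $(\mathcal Q,X)$ with $\operatorname{End}X\cong A_{\mathcal U}^{op}$.*

*Proof.* **Realizing the algebra.** Start with $\mathcal P$ and the left regular module $X=\Lambda$. It is rigid, $X_i=P_i$, and its endomorphisms are the right multiplications.

For each cokernel sequence $0\to P'\to P\to M\to0$ in (7), adjoin a vertex carrying $M$, an arrow for $P\to M$, and relations saying that the composite from $P'$ is zero. The relative complex is
$$\operatorname{Hom}_k(M,M)\to\operatorname{Hom}_k(P,M)\to\operatorname{Hom}_k(P',M),$$
which is acyclic. Using modules as names for their vertices, the Euler tensor changes by $(M-P+P')\otimes M$. Every member of $\mathcal M'$ now has a vertex.

For each pair $(M',M)=(M'_e,M_e)$, adjoin a vertex carrying $E=M\oplus M'$. Adjoin arrows for the inclusion $M\to E$ and the projection $E\to M'$, and the relation that their composite is zero. The relative complex is
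$$\operatorname{End}_kE\to\operatorname{Hom}_k(M,E)\oplus\operatorname{Hom}_k(E,M')\to\operatorname{Hom}_k(M,M').$$
Its only cohomology is $\operatorname{Hom}_k(M',M)=DM'\otimes M$, in degree zero. The Euler tensor changes by $(E-M)\otimes(E-M')$.

Call the resulting presentation $\mathcal Q$. The extended module $X$ is rigid. Its endomorphisms are the pairs $(\lambda,\varphi)\in\Lambda\oplus N$. Such a pair acts by $\lambda$ on the earlier vertices, and on $M_e\oplus M'_e$ by
$$(m,m')\mapsto(m\lambda+\varphi_e(m'),\ m'\lambda).$$
This is a right action of $\Lambda\ltimes N$. Thus $\operatorname{End}X\cong A_{\mathcal U}^{op}$.

**Adjusting the Euler tensor.** Let $H$ be the free abelian group on the vertices of $\mathcal Q$. Let $\varepsilon:H\to G$ send each vertex to the class of the right module it carries. Then $(\varepsilon\otimes\varepsilon)\chi(\mathcal Q)$ is the tensor (9).

Each new vertex came with an exact sequence
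$$0\to X_1\xrightarrow{i}X_2\xrightarrow{p}X_3\to0$$
of sums of vertex spaces, in which the entries of $pi$ are relations. The corresponding elements $\eta=X_1-X_2+X_3\in H$ span $\ker\varepsilon$.

For any such $\eta$ and any vertex $v$, we can subtract $\eta\otimes v$ from the Euler tensor. Adjoin an arrow $y:X_3\to v$ acting as zero, the relation $yp$, and the identities $(yp)i-y(pi)$. The relative complex, in degrees 1, 2 and 3, is $\operatorname{Hom}_k(-,X_v)$ applied to the exact sequence, so it is acyclic. Dually, we can subtract $v\otimes\eta$.

The right side of (9) is unchanged by the substitution
$$(\gamma,\alpha',\beta')\mapsto(\gamma+m\gamma',\ \alpha'-m\alpha,\ \beta'-m\beta).$$
The classes of the vertices generate the monoid $\mathcal S'$, and $\gamma'$ is $\mathcal S'$-ample. So for large $m$, the new $\gamma$ has a strictly positive lift to $H$. Lift the other five elements arbitrarily, and keep the same names. Then
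$$\chi(\mathcal Q)=\Phi(\gamma,\alpha,\beta)+\Phi(\gamma',\alpha',\beta')+\sum_\eta(\eta\otimes g_\eta+g'_\eta\otimes\eta)$$
for some $g_\eta,g'_\eta\in H$.

For large $n$, all $g_\eta+n\gamma$ and $g'_\eta+n\gamma$ are strictly positive. Subtract $\eta\otimes(g_\eta+n\gamma)$ and $(g'_\eta+n\gamma)\otimes\eta$ by the moves just described. After subtracting $n\sum\eta$ from both $\alpha$ and $\beta$, we have
$$\chi(\mathcal Q)=\Phi(\gamma,\alpha,\beta)+\Phi(\gamma',\alpha',\beta').$$

Add multiples of $\gamma$ to $\gamma',\alpha',\beta'$ to make them strictly positive. The second summand changes by an element of $\gamma\otimes H+H\otimes\gamma$, which we absorb by changing $\alpha$ and $\beta$. Then replace $(\alpha,\beta)$ by $(\alpha-m\gamma,\beta+m\gamma)$ with $m$ large. This leaves the tensor unchanged and makes $-\alpha$ and $\beta$ strictly positive.

Now apply Lemma 2.1 with $V'=V_0$, $\chi'=\chi_0$ and
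$$\mu:(q,a,b,q',a',b')\mapsto(\gamma,-\alpha,\beta,\gamma',\alpha',\beta').$$
The result is the required input. ∎

## 6. Proof of Theorem B

Let $\mathcal U_1,\dots,\mathcal U_r$ be the presentations in Theorem 3.1 that have a good module, and put $A_i=A_{\mathcal U_i}$. This list is nonempty, because inputs exist. For example, apply Lemma 2.1 to the presentation consisting of a single vertex, with module $k$ and $\mu(q,a,b,q',a',b')=(1,2,1,1,1,1)$.

By Proposition 5.2 and Theorem 3.1, for each $i$ there is an index $\phi(i)$ such that $\mathcal U_{\phi(i)}$ has a good module with endomorphism algebra $A_i^{op}$. Proposition 5.1 then gives a left $A_{\phi(i)}$-module $T_i$ with
$$\operatorname{pd}T_i\le3,\qquad\operatorname{Ext}^{>0}(T_i,T_i)=0,\qquad\operatorname{End}T_i\cong A_i^{op}.$$
It also gives a nonzero right $A_{\phi(i)}$-module $K_i$ with $K_i\otimes^{\mathbf L}T_i=0$.

The self-map $\phi$ of a finite nonempty set has a cycle $C$. Put
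$$A=\prod_{i\in C}A_i,\qquad T=\bigoplus_{i\in C}T_i,\qquad K=\bigoplus_{i\in C}K_i.$$
Since $\phi$ permutes $C$, the modules $T_i$ lie over distinct factors of $A$. Hence $\operatorname{End}_AT\cong A^{op}$, and this isomorphism makes $T$ a bimodule. All three conditions of Theorem B hold. This proves Theorem B, and with it Theorem A. ∎

The construction gives no small example. By the known case of dimension at most one, $\operatorname{id}\Gamma_\Gamma$ is two or three. We do not determine whether the value two can occur.

## References

[AR] M. Auslander, I. Reiten, *Applications of contravariantly finite subcategories*, Adv. Math. 86 (1991), 111–152.

[ARS] M. Auslander, I. Reiten, S. O. Smalø, *Representation Theory of Artin Algebras*, Cambridge University Press, 1995.

[Be] A. Beligiannis, *Cohen–Macaulay modules, (co)torsion pairs and virtually Gorenstein algebras*, J. Algebra 288 (2005), 137–211.

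[CT] W. Chang, Q. Tang, *Tilting completion and full-rank self-orthogonal modules*, arXiv:2608.20722.

[Ef] A. I. Efimov, *Wall finiteness obstruction for DG categories*, preprint, 2023.

[FGR] R. Fossum, P. Griffith, I. Reiten, *Trivial Extensions of Abelian Categories*, Lecture Notes in Math. 456, Springer, 1975.

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961).

[Kr] J. Krah, *A phantom on a rational surface*, Invent. Math. 235 (2024).

[Le] J. Lewin, *A matrix representation for associative algebras I*, Trans. Amer. Math. Soc. 188 (1974).

[Li] W. Li, *On a proof of the Gorenstein Symmetry Conjecture*, arXiv:2607.28011.

[NRS] A. Neeman, A. Ranicki, A. Schofield, *Representations of algebras as universal localizations*, Math. Proc. Cambridge Philos. Soc. 136 (2004).

[NS] P. Nicolás, M. Saorín, *Classical derived functors as fully faithful embeddings*, arXiv preprint, March 2014.

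[O1] OpenAI, *An algebra of infinite little finitistic dimension*, preprint, September 2026.

[O2] OpenAI, *A counterexample to Tachikawa's second conjecture*, preprint, September 2026.

[Sh] L. Shaul, *Gorenstein symmetry can fail for noetherian rings*, arXiv:2611.32871.

[Wa] C. T. C. Wall, *Finiteness conditions for CW-complexes*, Ann. of Math. 81 (1965).

[Za] A. Zaks, *Injective dimension of semi-primary rings*, J. Algebra 13 (1969).
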